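\documentclass{amsart}
\usepackage{amsmath,amsthm,amssymb}

\newcommand{\C}{\mathbb C}
\newcommand{\R}{\mathbb R}
\newcommand{\N}{\mathbb N}
\newcommand{\cA}{\mathcal A}
\newcommand{\cC}{\mathcal C}
\newcommand{\cD}{\mathcal D}
\newcommand{\cO}{\mathcal O}
\newcommand{\cS}{\mathcal S}
\newcommand{\cU}{\mathcal U}
\newcommand{\B}{\mathfrak B}
\newcommand{\m}{\mathfrak m}
\newcommand{\p}{\mathfrak p}
\newcommand{\q}{\mathfrak q}
\newcommand{\eps}{\varepsilon}
\newcommand{\ord}{\operatorname{ord}}
\renewcommand{\Re}{\operatorname{Re}}
\renewcommand{\Im}{\operatorname{Im}}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{prop}[theorem]{Proposition}
\newtheorem{cor}[theorem]{Corollary}
\newtheorem*{theoremA}{Theorem A}
\newtheorem*{theoremB}{Theorem B}
\newtheorem*{theoremC}{Theorem C}
\theoremstyle{remark}
\newtheorem*{question}{Question}
\numberwithin{equation}{section}

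\begin{document}

\title{Bounds and noetherianity in quasianalytic local rings}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
We show that whether the local rings of a quasianalytic Denjoy--Carleman class are noetherian depends on the class. For Denjoy's classes, with weights $(\log k)^{sk}$, $0<s\le1$, they are noetherian in every number of variables, and they have the Artin approximation property. For a suitable other quasianalytic class they fail to be noetherian as soon as there are two variables.
\end{abstract}

\maketitle

\section*{Introduction}

This paper is about finite generation of ideals in rings of quasianalytic germs. A \textbf{weight} is a sequence $M=(M_k)$ with $M_0=1$ whose quotients $m_k=M_k/M_{k-1}$ satisfy $1\le m_k\le m_{k+1}$ and $m_k\le C^k$ for some $C$. Let $\cC_n(M)$ be the ring of germs at $0\in\R^n$ of smooth complex-valued functions $u$ satisfying
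$$|\partial^\alpha u|\le C^{|\alpha|+1}\,|\alpha|!\,M_{|\alpha|}\qquad(\alpha\in\N^n)$$
near $0$, for some $C$. The weight is \textbf{quasianalytic} if $\sum 1/(km_k)=\infty$. By the Denjoy--Carleman theorem, this says that a germ $u\in\cC_n(M)$ is determined by its Taylor series $\hat u\in\C[[x]]$. In that case $\cC_1(M)$ is a discrete valuation ring. It is an old problem whether $\cC_n(M)$ is noetherian for $n\ge2$; see \cite{BM04} and the survey \cite{T08}. Our main result concerns the classes with which Denjoy \cite{Denjoy} began the subject.

\begin{theoremA}
Let $0<s\le1$ and $M_k=(\log(k+e))^{sk}$. Then $\cD_n:=\cC_n(M)$ is noetherian for every $n$.
\end{theoremA}

These weights are quasianalytic, and $\cD_n$ contains non-analytic germs. The usual route to noetherianity is not available for them: Weierstrass division fails by Childress \cite{Childress}, and Weierstrass preparation fails by \cite{ABBNZ}. We know of no earlier non-analytic quasianalytic class for which the problem was decided, in either direction, for any $n\ge2$. Theorem~A has the following consequence.

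\begin{theoremB}
The ring $\C[[x]]$ is faithfully flat over $\cD_n$. Every solution in $\C[[x]]$ of a finite system of polynomial equations over $\cD_n$ can be approximated to any order by solutions in $\cD_n$.
\end{theoremB}

The closest earlier results come from resolution of singularities, which is available in quasianalytic classes \cite{BM04,RSW}. Belotto da Silva, Biborski and Bierstone \cite{BBB} use it to pass from formal to smooth solutions of one equation in one unknown, for example a division problem. Their solutions belong to a larger class, with weight $(M_{pk})$, and a loss of this kind is unavoidable when functions are blown down \cite{BBK}. In Theorem~B there is no loss. The next theorem shows that quasianalyticity alone does not give such a result.

\begin{theoremC}
There are a quasianalytic weight $M$ and a germ $g\in\cC_2(M)$ such that $x^2+y^6$ divides $\hat g$ in $\C[[x,y]]$, but does not divide $g$ in $\cC_2(M)$. For this weight, $\cC_n(M)$ is not noetherian for any $n\ge2$.
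\end{theoremC}

All three theorems hold for real-valued germs as well. We do not determine exactly which weights give noetherian rings.

The method resembles that of Aschenbrenner \cite{A}, which suggested our use of valuation rings. He turns uniform bounds for linear equations over a family of rings into algebraic properties of one ring, the ring of sequences of bounded degree in their direct product. We take the direct product of the rings of holomorphic functions on tubes of width $2^{-j}$ around $\R^n$, and replace bounded degree by polynomial growth of the norm. Dividing by very small sequences gives a ring $\cA$ in which $\cD_n$ is the fixed ring of the shift. Bounds that are uniform in $j$ become statements about homomorphisms from $\cA$ to valuation rings, and equations solved in $\cA$ can be brought back to $\cD_n$. The proof of Theorem~C has a parallel in \cite[\S3]{A}: a sequence of violations of a bound is assembled into one equation with no solution.

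Several other ingredients are classical. Describing smooth classes by holomorphic approximation goes back to Bernstein, Beurling and Dyn'kin \cite{Dynkin}. Quotients of moderate by negligible families are familiar from the work of Robinson and Colombeau. Section~\ref{S:ci} follows the interpolation theory of H\"ormander and Berenstein--Taylor \cite{BT}. Theorem~C combines Thilliez's non-closed ideals in non-quasianalytic classes \cite{T01} with Mandelbrojt's device of alternating two rates of growth \cite{Mandelbrojt}.

\subsection*{Organization of the paper}
Section~\ref{S:prelim} collects the tools we need. Section~\ref{S:seq} introduces $\cA$. In Section~\ref{S:formal} we show that formal ideal membership implies membership in each of the valuation rings attached to $\cA$. Section~\ref{S:ci} treats division by generically smooth complete intersections. Theorems A and B are proved in Section~\ref{S:noeth}, and Theorem~C in Section~\ref{S:counter}, which is independent of Sections \ref{S:seq}--\ref{S:noeth}.

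\section{Preliminaries}\label{S:prelim}

\subsection*{Germs}
Let $M$ be quasianalytic. The following facts are in \cite{BM04,T08}. The class is closed under differentiation, composition and implicit functions. A germ whose Taylor series is divisible by a monomial is itself divisible by it. The ring $\cC_n(M)$ is local with maximal ideal $\m=(x_1,\dots,x_n)$, and its completion is $\C[[x]]$. For an ideal $I$ put $\hat I=I\,\C[[x]]$. Then
\begin{equation}\label{closure}
\hat u\in\hat I\quad\Longleftrightarrow\quad u\in\textstyle\bigcap_k(I+\m^k).
\end{equation}
Until Section~\ref{S:counter} we fix $s$ and write $\cD=\cD_n$. We use the maximum norm on $\C^n$. Ultrafilters $\cU$ are non-principal ultrafilters on $\N$. Once $\cU$ is given, ``almost all'', limits and $O$-estimates refer to $\cU$.

\begin{lemma}\label{chart}
Let $t_j\to0$ in $\R^d$ along $\cU$. Consider finitely many pairs $(\varphi,\psi)$ of real germs in $\cD_d$ with $\psi(t_j)\ne0$ and $\varphi(t_j)=O(\psi(t_j))$. Then there are a map germ $\pi\colon(\R^d,0)\to(\R^d,0)$ with components in $\cD_d$, and points $w_j\to0$ with $\pi(w_j)=t_j$ for almost all $j$, such that each $\psi\circ\pi$ is a monomial times a unit and divides $\varphi\circ\pi$.
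\end{lemma}
\begin{proof}
Take the product of the non-zero germs among all the $\varphi$, $\psi$, $\varphi-\psi$. By \cite[\S5]{BM04} there is a proper surjective map of manifolds of our class, onto a neighborhood of $0$, which makes this product locally a monomial times a unit. Lift the $t_j$, and choose such coordinates at the limit of the lifts. Each factor is then a monomial times a unit, so one of $\varphi\circ\pi$, $\psi\circ\pi$ divides the other \cite[Lemma~4.7]{BM88}. If $\psi\circ\pi$ did not divide $\varphi\circ\pi$, their quotient $(\psi/\varphi)\circ\pi$ would vanish at $0$. This contradicts $\varphi(t_j)=O(\psi(t_j))$.
\end{proof}

\begin{lemma}\label{jacobian}
Let $\q$ be a prime ideal of $\cD$. There are $h=(h_1,\dots,h_c)$ in $\q$, a $c\times c$ minor $a\notin\q$ of the Jacobian matrix of $h$, and $N_0\in\N$, such that
$$\hat a^{N_0}\,\hat\q\subseteq(\hat h)+\hat\q^2 .$$
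\end{lemma}
\begin{proof}
Choose $h$ and $a\notin\q$ with $c$ maximal (for $c=0$, take $a=1$). Say $a$ belongs to the first $c$ variables. For $l>c$, the derivation
$$u\mapsto\det\partial(h,u)/\partial(x_1,\dots,x_c,x_l)$$
preserves $\q$, by maximality. So it preserves $\hat\q$ and, in characteristic zero, every minimal prime $\mathfrak P$ of $\hat\q$. If $\hat a\notin\mathfrak P$, it follows that the gradients of the elements of $\mathfrak P$ span a space of dimension $c$ modulo $\mathfrak P$. By the Jacobian criterion for $\C[[x]]$ \cite[\S30]{M86}, $\mathfrak P$ has height $c$.

The ring $S=\C[[x]][1/\hat a]/(\hat h)$ is regular, so it is a finite product of domains. We have just seen that the minimal primes of $\hat\q S$ are minimal primes of $S$. Hence $\hat\q S$ is the zero ideal or the unit ideal in each factor, and $\hat\q S=\hat\q^2S$.
\end{proof}

\subsection*{Diagrams and division}
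Order $\N^n$ first by length and then lexicographically, and write $\prec$ for this order. The \textbf{initial exponent} of a non-zero power series is the least exponent in its support. The initial exponents of the elements of an ideal form its \textbf{diagram} $\Delta=\bigcup_{i=1}^m(\alpha_i+\N^n)$.

Partition $\Delta$ into subsets of the sets $\alpha_i+\N^n$. This gives linear operators $Q_i$, $R$ on power series in $\xi=(\xi_1,\dots,\xi_n)$, with
$$F=\sum_i\xi^{\alpha_i}Q_i(F)+R(F),$$
where $R(F)$ is supported outside $\Delta$. Let $p_i=\xi^{\alpha_i}+e_i$. If $F+\sum e_iQ_i(F)=E$, then
\begin{equation}\label{division}
E=\sum_i p_iQ_i(F)+R(F).
\end{equation}
Given $E$, a geometric series produces a unique such $F$ in two cases. The first is the Banach algebra $\B$ of series in $\xi$ with absolutely summable coefficients, if $\sum\|e_i\|\le\frac12$. The second is $\B[[w]]$ or $\C[\xi][[w]]$, if the $e_i$ vanish at $w=0$.

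\subsection*{Extension with bounds}
We use the Ohsawa--Takegoshi--Manivel theorem in the following form, a special case of the main theorem of \cite{Demailly}.

\begin{theorem}\label{OT}
Let $D\subseteq\C^n$ be open and pseudoconvex, and let $\varphi$ be plurisubharmonic on $D$. Let $H_1,\dots,H_i$ be holomorphic on $D$ and bounded by $C_0$, with $dH_1\wedge\dots\wedge dH_i\ne0$ on their common zero set $V$. Every holomorphic $u$ on $V$ for which the right side below is finite has a holomorphic extension $U$ to $D$ with
$$\int_D|U|^2e^{-\varphi}\le C(n,C_0)\int_V\frac{|u|^2e^{-\varphi}}{|dH_1\wedge\dots\wedge dH_i|^2}.$$
\end{theorem}

\section{Rings of Sequences}\label{S:seq}

Put $\rho_j=2^{-j}$ and
$$\eps_j(\kappa)=\exp\bigl(-\exp(\kappa\rho_j^{-1/s})\bigr)\qquad(\kappa>0).$$
Sequences need only be defined for large $j$. A sequence of numbers is \textbf{moderate} if it is $O(\rho_j^{-K})$ for some $K$, and \textbf{negligible} if it is $O(\eps_j(\kappa))$ for some $\kappa>0$. Positive powers, moderate multiples and tail sums of negligible sequences are negligible.

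Let $\mu$ be either $0$ or a non-constant monomial in $w=(w_1,\dots,w_d)$. For $0<\delta<\frac12$ put
$$\Omega_j(\delta)=\{w\in\C^d: |\Re w|<\delta,\ |\Im w|<\delta\rho_j,\ |\mu(w)|<\delta\rho_j\}.$$
This set contains the polydisc of radius $\delta\rho_j$ about $0$, and $\Omega_j(\delta/2)\subseteq\Omega_{j+1}(\delta)\subseteq\Omega_j(\delta)$.

Let $B$ be $\C$ or $\B$. Consider sequences of holomorphic maps $\Phi_j\colon\Omega_j(\delta)\to B$, for some $\delta$, whose sup norms are moderate. Identify two of them if their difference is negligible on $\Omega_j(\delta')$ for some $\delta'$. We obtain a ring $\cA(\mu,B)$. The shift $\tau(\Phi_j)=(\Phi_{j+1})$ is an endomorphism of this ring, and we let $\cS(\mu,B)$ be its fixed ring.

For $\Phi\in\cS(\mu,B)$ the differences $\Phi_{j+1}-\Phi_j$ are negligible. By telescoping, the $\Phi_j$ are uniformly bounded, and their Taylor series at $0$ converge coefficientwise to some $\hat\Phi\in B[[w]]$. Moreover $\Phi_j$ is uniformly as close to $\hat\Phi(0)$ as we like on $\Omega_j(\delta)$, if $\delta$ is small and $j$ is large.

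\subsection*{Propagation of smallness}
The next lemma is the place where $s\le1$ is needed.

\begin{lemma}\label{propagation}
The homomorphism $\cS(\mu,B)\to B[[w]]$, $\Phi\mapsto\hat\Phi$, is injective.
\end{lemma}
\begin{proof}
Suppose $\hat\Phi=0$. We may assume that $\|\Phi_j\|\le1$ and $\|\Phi_{j+1}-\Phi_j\|\le\eps_j:=\eps_j(\kappa)$ on $\Omega_j(\delta)$. By Cauchy's estimates, the coefficient of $w^\beta$ in $\Phi_j$ has norm at most $\sum_{i\ge j}\eps_i(\delta\rho_i)^{-|\beta|}$. For large $j$ and
$$|\beta|\le k_j:=\exp(\tfrac12\kappa\rho_j^{-1/s}),$$
this is at most $\sum_{i\ge j}\eps_i^{1/2}$. On the polydisc of radius $\delta\rho_j/2$, the terms with $|\beta|>k_j$ contribute $O((2/3)^{k_j})$. So $\|\Phi_j\|\le\eps_j(\kappa')$ on that polydisc, for some $\kappa'>0$ and all large $j$.

Let $\delta'$ be small, $w\in\Omega_j(\delta')$ and $\sigma=\delta\rho_j/(4\delta')$. If $j$ is large and $\zeta\in\C$ is within distance $\sigma$ of $[0,1]$, then $|\zeta|\le2$ and
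$$|\Re\zeta w|\le4\delta',\qquad |\Im\zeta w|\le(2\delta'+\delta/4)\rho_j,\qquad |\mu(\zeta w)|\le2^{\deg\mu}\delta'\rho_j,$$
the last condition being void if $\mu=0$. Thus $\zeta w\in\Omega_j(\delta)$. For $|\zeta|\le\sigma/4$ the point $\zeta w$ lies in the polydisc above.

Apply the three circles theorem to $\zeta\mapsto\Phi_j(\zeta w)$, with radii $\sigma/4$, $\sigma/2$, $\sigma$ and with centers moving along $[0,1]$ in steps of $\sigma/4$. Each step replaces the bound by its square root, and at most $1+16\delta'/(\delta\rho_j)$ steps are needed. Hence
$$\|\Phi_j(w)\|\le\exp\Bigl(-\tfrac12\exp\bigl(\kappa'\rho_j^{-1/s}-16\delta'\delta^{-1}\rho_j^{-1}\bigr)\Bigr).$$
Since $1/s\ge1$, this is negligible once $16\delta'<\kappa'\delta$.
\end{proof}

\begin{cor}\label{monomial}
If $\Phi\in\cS(\mu,B)$ and a monomial divides $\hat\Phi$, then it divides $\Phi$ in $\cS(\mu,B)$.
\end{cor}
\begin{proof}
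It is enough to treat a variable $w_l$. Let $\Psi_j$ be obtained from $\Phi_j$ by setting $w_l=0$. Then $\hat\Psi=0$, so $\Psi=0$. By the maximum principle in $w_l$, the norm of $(\Phi_j-\Psi_j)/w_l$ on $\Omega_j(\delta/2)$ is at most $4/(\delta\rho_j)$ times that of $\Phi_j$ on $\Omega_j(\delta)$. The same estimate applies to consecutive differences, so these quotients define an element of $\cS(\mu,B)$.
\end{proof}

\subsection*{Germs as fixed sequences}
Write $\cA=\cA(0,\C)$ for $d=n$. We denote representatives of $u,g,a,\ldots\in\cA$ by $(U_j),(G_j),(A_j),\ldots$.

\begin{prop}\label{exact}
Taking limits at real points identifies $\cS(0,\C)$ with $\cD$. The resulting sequence of $\cD$-modules
$$0\longrightarrow\cD\longrightarrow\cA\xrightarrow{\ \tau-1\ }\cA\longrightarrow0$$
is exact.
\end{prop}
\begin{proof}
Let $(U_j)\in\cS(0,\C)$. We have $\sup_{t\ge1}e^{-t}(\log t)^k\le(2\log(k+e))^k$, as one sees by separating the cases $t\le(k+e)^2$ and $t>(k+e)^2$. It follows that
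$$\sum_j\eps_j(\kappa)\rho_j^{-k}\le C^{k+1}(\log(k+e))^{sk}.$$
By Cauchy's estimates, $\lim U_j$ therefore belongs to $\cD$. The limit determines the class of $(U_j)$, by Lemma~\ref{propagation}.

Conversely, let $u\in\cD$. For small $\delta_0$, the periodic function $u(\delta_0\cos\vartheta_1,\dots,\delta_0\cos\vartheta_n)$ is in our class. Integrating by parts about $|\nu|/(C\log^s|\nu|)$ times shows that its Fourier coefficients are
$$O\bigl(\exp(-c_0|\nu|/\log^s(|\nu|+e))\bigr)$$
for some $c_0>0$. They give the Chebyshev expansion of $u$ on $[-\delta_0,\delta_0]^n$. Let $U_j$ be its partial sum over $|\nu|\le n_j:=\exp(\rho_j^{-1/s})$. The Chebyshev polynomial of index $\nu$ is bounded by $e^{C\delta\rho_j|\nu|}$ on $\Omega_j(\delta)$, and $\log^s(n_{j+1}+e)\le3/\rho_j$ for large $j$. So for small $\delta$, the difference $U_{j+1}-U_j$ is $O\bigl(\sum_{|\nu|>n_j}e^{-c_0\rho_j|\nu|/4}\bigr)$ there. This is negligible.

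Finally, $\tau-1$ is onto, since it sends $\bigl(\sum_{i<j}V_i\bigr)_j$ to $(V_j)$.
\end{proof}

For $u\in\cD$, telescoping also shows that each derivative $\partial^\alpha U_j$ is bounded on $\Omega_j(\delta)$ uniformly in $j$. At real points it differs negligibly from $\partial^\alpha u$.

\subsection*{Points}
A \textbf{point} $P$ consists of an ultrafilter $\cU$ and a sequence $z_j\in\C^n$ with $z_j\to0$ and $\Im z_j/\rho_j\to0$ along $\cU$. Let $\cO_P$ be the ring of complex sequences that are moderate along $\cU$, modulo those that are negligible along $\cU$. It is a valuation domain. Evaluation gives a homomorphism
$$\cA\to\cO_P,\qquad u\mapsto u(P):=(U_j(z_j)).$$
It does not change if the $z_j$ are moved by a negligible amount. Vanishing at points is equivalent to a uniform bound:

\begin{lemma}\label{uniform}
Let $u\in\cA$ and $Y_j\subseteq\C^n$. Suppose $u(P)=0$ for every point $P$ with $z_j\in Y_j$ for almost all $j$. Then $U_j$ is negligible on $Y_j\cap\Omega_j(\delta)$ for some $\delta$.
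\end{lemma}
\begin{proof}
Otherwise there are indices $j_3<j_4<\cdots$ and $z_{j_m}\in Y_{j_m}\cap\Omega_{j_m}(1/m)$ with $|U_{j_m}(z_{j_m})|>\eps_{j_m}(1/m)$. Any ultrafilter containing $\{j_3,j_4,\dots\}$ gives a point at which $u$ does not vanish.
\end{proof}

\section{Formal Membership and Valuation Rings}\label{S:formal}

This section is devoted to the following result.

\begin{theorem}\label{valuative}
Let $f_1,\dots,f_r,g\in\cD$ with $\hat g\in(\hat f_1,\dots,\hat f_r)$. Then
$$g(P)\in\bigl(f_1(P),\dots,f_r(P)\bigr)\cO_P\qquad\text{for every point $P$.}$$
\end{theorem}

The plan is to join $P$ to the origin by a chart along which one division algorithm works. The remainder has Taylor series zero, and so it vanishes by Lemma~\ref{propagation}.

Write $z_j=x_j+iy_j$ and put $r_j=\max(|y_j|,\rho_j^2)$. Then $\rho_j^2\le r_j=o(\rho_j)$. Consider the prime ideal
$$\q=\{u\in\cD: U_j(z_j)=O(r_j^L)\text{ for all }L\}.$$
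Take $h$, $a$, $N_0$ as in Lemma~\ref{jacobian}, and finitely many elements $q_l\in\q$ that generate $\hat\q$.

\subsection*{A standard basis}
For $u\in\cD$ put $u(x+\zeta)=\sum_\beta\partial^\beta u\,\zeta^\beta/\beta!\in\cD[[\zeta]]$. Let $\Delta=\bigcup_{i=1}^m(\alpha_i+\N^n)$ be the diagram of the ideal generated by the $f_l(x+\zeta)$ over the fraction field of $\cD/\q$. Truncating multipliers and clearing denominators, we find $u_{il}\in\cD[\zeta]$ such that
$$E_i:=\sum_l u_{il}\,f_l(x+\zeta)=\sum_\beta b_{i\beta}\zeta^\beta$$
satisfies $b_i:=b_{i\alpha_i}\notin\q$, and $b_{i\beta}\in\q$ for $\beta\prec\alpha_i$.

Put $b=ab_1\cdots b_m$. Since $b\notin\q$, there is $K\ge1$ with $|B_j(z_j)|^2\ge2r_j^K$ for almost all $j$. Choose a vector $\omega$ of positive integers such that
\begin{equation}\label{weights}
\omega\cdot\beta>\omega\cdot\alpha_i+K\qquad\text{whenever }\beta\succ\alpha_i.
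\end{equation}
This is possible because there are only finitely many $\alpha_i$. Finally fix
$$L>(N_0+2)K+\max_i\omega\cdot\alpha_i+\max_l\omega_l .$$

\subsection*{A chart}
For $u\in\cD$ let $u^{[L]}(x,y)=\sum_{|\beta|<L}\partial^\beta u(x)(iy)^\beta/\beta!$. Taylor's formula gives
$$U_j(z_j)=u^{[L]}(x_j,y_j)+O(r_j^L).$$
Apply Lemma~\ref{chart} in the variables $(x,y,r)$, to the points $(x_j,y_j,r_j)$ and the pairs
$$(y_l,r),\qquad(\Re q_l^{[L]},r^L),\qquad(\Im q_l^{[L]},r^L),\qquad(r^K,|b^{[L]}|^2).$$
We obtain $\pi(w)=(x(w),y(w),r(w))$ and real points $w_j\to0$. Here $r(w)$ is a unit times a non-constant monomial $\mu(w)$, and $y(w)=\mu(w)y'(w)$.

Let $\hat z\in\C[[w]]^n$ be the Taylor series of $x(w)+iy(w)$. For $u\in\cD$, the series $\hat u(\hat z)$ agrees modulo $\mu^L$ with the Taylor series of $u^{[L]}\circ\pi$. Therefore
\begin{equation}\label{near}
\hat u(\hat z)\in(\mu^L)\ \text{ for all }u\in\q,\qquad \hat b(\hat z)\text{ divides }\mu^K .
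\end{equation}

Put $\cS=\cS(\mu,\B)$ and $\mu^\omega\xi=(\mu^{\omega_1}\xi_1,\dots,\mu^{\omega_n}\xi_n)$. Let $X_j$ and $Y_j'$ represent $x(w)$ and $y'(w)$, as in Proposition~\ref{exact}. For $u\in\cD$ define $u^\flat$ by
$$u^\flat_j(w)=U_j\bigl(X_j(w)+i\mu(w)Y'_j(w)+\mu(w)^\omega\xi\bigr).$$
If $w\in\Omega_j(\delta)$, $|\xi|\le2$ and $j$ is large, the argument of $U_j$ has real part $O(\delta)$ and imaginary part $O(\delta\rho_j)$. So for small $\delta$ this is defined, and $u\mapsto u^\flat$ is a homomorphism $\cD\to\cS$. The Taylor series of $u^\flat$ is $\hat u(\hat z+\mu^\omega\xi)$, which lies in $\C[\xi][[w]]$.

Since $|\mu(w_j)|\asymp r_j=o(\rho_j)$, we have $w_j\in\Omega_j(\delta)$ for almost all $j$, whatever $\delta$ is. Evaluation at $w=w_j$, $\xi=0$ is thus a homomorphism $\cS\to\cO_P$. It sends $u^\flat$ to $u(P)$. It sends $\mu$ to a unit, because $r_j\ge\rho_j^2$.

\subsection*{Division along the chart}
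Map $\cD[\zeta]$ to $\cS$ by $u\mapsto u^\flat|_{\xi=0}$ and $\zeta\mapsto\mu^\omega\xi$. Using the images of the $u_{il}$ as multipliers, we get $E_i^\flat\in(f_1^\flat,\dots,f_r^\flat)\cS$ with Taylor series
$$\sum_\beta\hat b_{i\beta}(\hat z)\,\mu^{\omega\cdot\beta}\xi^\beta .$$
By \eqref{near}, the coefficient of $\xi^{\alpha_i}$ is a unit times a monomial $\mu_i$ that divides a power of $\mu$. By \eqref{weights} and \eqref{near}, all other coefficients are divisible by $\mu\mu_i$. Corollary~\ref{monomial} now gives $p_i\in\cS$, a constant multiple of $E_i^\flat/\mu_i$, such that the Taylor series of $p_i-\xi^{\alpha_i}$ vanishes at $w=0$.

For small $\delta$ and large $j$, the elements $p_i-\xi^{\alpha_i}$ have total norm at most $\frac12$ on $\Omega_j(\delta)$. So we can apply \eqref{division} for each $j$ and $w$. The solution depends holomorphically and in a Lipschitz manner on the data. We obtain
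\begin{equation}\label{remainder}
g^\flat=\sum_ip_iv_i+v\qquad(v_i,v\in\cS),
\end{equation}
where $v$ is supported outside $\Delta$. The Taylor series obey the same division, so they lie in $\C[\xi][[w]]$. The hypothesis on $\hat g$ shows that some power of $\mu$ multiplies $\hat v$ into the ideal of $\C[\xi][[w]]$ generated by the $\hat f_l(\hat z+\mu^\omega\xi)$.

\begin{lemma}
$\hat v=0$.
\end{lemma}
\begin{proof}
Suppose not. Restrict to a line $w=tw_0$ on which $\hat v$ and $\mu$ remain non-zero. From now on $\hat z$ and $\mu$ are series in $t$. Put $\nu=\ord_t\mu$.

By \eqref{near}, $\ord\hat h(\hat z)\ge L\nu$ and $\ord\hat a(\hat z)\le K\nu$. Newton's method gives $z_0\in(t\C[[t]])^n$ with
$$\hat h(z_0)=0,\qquad \ord(z_0-\hat z)\ge(L-K)\nu .$$
In particular $\ord\hat b(z_0)\le K\nu$. Let $\lambda$ be the least order of the $\hat q_l(z_0)$. Then $\lambda\ge(L-K)\nu>N_0K\nu$, while Lemma~\ref{jacobian} gives $N_0K\nu+\lambda\ge2\lambda$. So $\lambda=\infty$. Thus the homomorphism $u\mapsto\hat u(z_0)$ kills $\q$ and kills no $b_i$.

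Let $J\subseteq\C((t))[[\xi]]$ be generated by the $\hat f_l(z_0+\mu^\omega\xi)$. Specializing $E_i$ at $z_0$, substituting $\zeta=\mu^\omega\xi$ and dividing by the initial coefficient, we get $p_i'\in J$ with initial exponent $\alpha_i$. By \eqref{weights}, $p_i'$ lies in $\C[\xi][[t]]$ and $p_i'\equiv\xi^{\alpha_i}$ modulo $t$. So the diagram of $J$ contains $\Delta$.

In fact it equals $\Delta$. Indeed, the number of exponents $\preceq\beta$ in a diagram is the rank of a finite matrix, formed from the coefficients of monomial multiples of the generators. For the $f_l(x+\zeta)$ this matrix has entries in $\cD$, and its rank at $z_0$ is at most its rank modulo $\q$. Rescaling the variables does not affect the diagram.

Translation of $\xi$ by $(z_0-\hat z)/\mu^\omega\in(t\C[[t]])^n$ is an automorphism of $\C[\xi][[t]]$ and is the identity modulo $t$. It carries $\hat v$ into $J$. After dividing by a power of $t$, we get an element of $J\cap\C[\xi][[t]]$ whose reduction modulo $t$ is non-zero and supported outside $\Delta$. Divide this element by the $p_i'$, using \eqref{division}. The remainder has the same reduction, so it is a non-zero element of $J$ supported outside $\Delta$. This is impossible.
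\end{proof}

By Lemma~\ref{propagation}, $v=0$. Now evaluate \eqref{remainder} in $\cO_P$. Each $\mu_i$ becomes a unit, so each $p_i$ lands in the ideal generated by the $f_l(P)$. This proves Theorem~\ref{valuative}. \qed

\section{Complete Intersections}\label{S:ci}

Fix $h_1,\dots,h_c\in\cD$ and let $a=\det(\partial h_i/\partial x_l)_{i,l\le c}$. For $0\le i\le c$, let $I_i$ be the ideal $(h_1,\dots,h_i)$ of $\cD$. Let $Z_i$ be the set of points at which $h_1,\dots,h_i$ vanish and $a$ does not. In this section $N$ stands for positive integers that \emph{depend only on $n$}. It may change from one occurrence to the next.

\subsection*{Local geometry}
We often drop the index $j$. Let $H_1,\dots,H_c$ represent $h_1,\dots,h_c$, and represent $a$ by their Jacobian minor $A$. For $\delta>0$ and a positive negligible sequence $\eta$, put
$$D=\{z\in\Omega_j(\delta):|A(z)|>\eta_j\},\qquad V^i=\{z\in D:H_1(z)=\dots=H_i(z)=0\}.$$
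The set $D$ is pseudoconvex and each $V^i$ is smooth. To \textbf{shrink} $D$ means to decrease $\delta$ and to replace $\eta$ by a larger negligible sequence.

The map $\Theta=(H_1,\dots,H_c,z_{c+1},\dots,z_n)$ has determinant $A$ and uniformly bounded first and second derivatives. By the inverse function theorem there is $\theta>0$, independent of $j$, with the following properties. Let $z$ lie in the domain with parameters $(\delta/2,2\eta)$, and let $B(z)$ be the ball of radius $\theta\rho|A(z)|$ about $z$. Then:
\begin{itemize}
\item $B(z)\subseteq D$, and $|A|$ is within a factor $2$ of $|A(z)|$ on $B(z)$;
\item $\Theta$ is injective on $B(z)$, and its inverse has derivative $O(1/|A(z)|)$;
\item $\Theta(B(z))$ contains the ball of radius $\theta^2\rho|A(z)|^2$ about $\Theta(z)$.
\end{itemize}

We note two consequences. First, a point of $Z_i$ can be moved by a negligible amount so that $z_j\in V^i$ for almost all $j$. We always assume this has been done. Second, if $v$ is holomorphic on $V^{i-1}$ and $z\in V^{i-1}$ is as above, then
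\begin{equation}\label{disc}
|v(z)|\le C\rho^{-1}|A(z)|^{-2}\sup_{V^{i-1}\cap B(z)}|H_iv| .
\end{equation}
To see this, put $r=\theta^2\rho|A(z)|^2/2$. The case $|H_i(z)|\ge r/2$ is clear. Otherwise use the maximum principle on the disc of radius $r$ along which only the $i$th coordinate of $\Theta$ varies.

\begin{lemma}\label{extension}
Let $u_j$ be holomorphic on $V^i$, with $|u_j|\le\lambda_j|A|^{-m}$ for some numbers $\lambda_j$.
\begin{enumerate}
\item After shrinking $D$, the function $u_j$ has a holomorphic extension $U_j$ to $D$ with $|U_j|\le C\lambda_j\rho^{-2n}|A|^{-m-2n-2}$.
\item If $(\lambda_j)$ is moderate, there is $\tilde u\in\cA$ whose value at each point of $Z_i$ is the class of $A(z_j)^{m+2n+4}u_j(z_j)$.
\end{enumerate}
\end{lemma}
\begin{proof}
Shrink $D$ once. The part of $V^i$ where $2^{-k-1}<|A|\le2^{-k}$ is covered by $O((2^k/\rho)^{2n})$ balls $B(z)$. In each of them $V^i$ has volume $O(1)$, as one sees in the coordinates $\Theta$. Hence
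$$\int_{V^i}|A|^{2n+2}=O(\rho^{-2n}).$$
Also $|A|=O(|dH_1\wedge\dots\wedge dH_i|)$. Apply Theorem~\ref{OT} with $e^{-\varphi}=|A|^{2m+2n+4}$; here $\varphi$ is pluriharmonic on $D$. Shrinking again and using the mean value inequality on $B(z)$, we get (1).

For (2), let $\chi$ be a smooth function that vanishes on $[0,\frac32]$ and equals $1$ on $[2,\infty)$. The function
$$W=\chi(|A|/\eta)\,A^{m+2n+4}U_j,$$
extended by zero, is smooth and moderate on the convex set $\Omega_j(\delta)$. Its $\bar\partial$ is bounded by a moderate multiple of $\eta$, so it is negligible. H\"ormander's theorem \cite[Ch.~IV]{Hormander} gives $W'$ with $\bar\partial W'=\bar\partial W$ and negligible $L^2$ norm. By the interior estimate for $\bar\partial$, the function $W'$ is negligible on $\Omega_j(\delta/2)$. Let $\tilde u$ be the class of $W-W'$.
\end{proof}

\subsection*{Division in $\cA$ and descent}

\begin{prop}\label{nullstellensatz}
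Let $u\in\cA$.
\begin{enumerate}
\item If $u$ vanishes on $Z_i$, then $a^Nu\in I_i\cA$.
\item If $h_iu\in I_{i-1}\cA$, then $a^Nu\in I_{i-1}\cA$.
\end{enumerate}
\end{prop}
\begin{proof}
(1) By Lemma~\ref{uniform}, $AU$ is negligible on the zero set of $H_1,\dots,H_i$ in some $\Omega_j(\delta)$. For $i=0$ this says $au=0$. Let $i>0$. After shrinking, $U$ is negligible on $V^i$. Extend $U|_{V^i}$ to a function $E$ by Lemma~\ref{extension}(1), so that $A^{2n+2}E$ is negligible on $D$.

The function $(U-E)/H_i$ is holomorphic on $V^{i-1}$. By \eqref{disc}, after shrinking it is bounded by a moderate multiple of $|A|^{-2n-4}$. Lemma~\ref{extension}(2) gives $v\in\cA$ such that $a^{4n+8}u-h_iv$ vanishes on $Z_{i-1}$. Now use induction on $i$.

(2) Here $H_iU$ is negligible on $V^{i-1}$, after shrinking. By \eqref{disc}, $u$ vanishes on $Z_{i-1}$, and (1) applies.
\end{proof}

\begin{cor}\label{descent}\
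\begin{enumerate}
\item If $u\in\cD$ vanishes on $Z_c$, then $a^Nu\in I_c$.
\item If $u\in\cA$ and $\tau u-u$ vanishes on $Z_c$, then some $b\in\cD$ agrees with $a^Nu$ on $Z_c$.
\end{enumerate}
\end{cor}
\begin{proof}
The map $\tau-1$ is $\cD$-linear and onto, with kernel $\cD$. Therefore
\begin{equation}\label{lift}
(\tau-1)v\in I_i\cA\quad\Longrightarrow\quad v\in\cD+I_i\cA .
\end{equation}
Together with Proposition~\ref{nullstellensatz}(1), this gives (2).

For (1) it now suffices to show $a^N(\cD\cap I_i\cA)\subseteq I_i$. We use induction on $i$, the case $i=0$ being clear. Let $u=\sum_{l\le i}h_lv_l\in\cD$ with $v_l\in\cA$. Applying $\tau-1$ gives $h_i(\tau-1)v_i\in I_{i-1}\cA$. By Proposition~\ref{nullstellensatz}(2) and \eqref{lift}, we have $a^Nv_i\in v+I_{i-1}\cA$ for some $v\in\cD$. Then $a^Nu-h_iv\in\cD\cap I_{i-1}\cA$, and the inductive hypothesis applies.
\end{proof}

\section{Finite Generation of Ideals}\label{S:noeth}

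We now prove Theorem~A, starting as in the proof of Cohen's criterion. Suppose $\cD$ is not noetherian, and let $\p$ be maximal among the ideals that are not finitely generated. Then $\p$ is prime \cite[Theorem~3.4]{M86}, and $\cD/\p$ is noetherian.

If $d\notin\p$, then $\p+(d)=I+(d)$ for some finitely generated $I\subseteq\p$. Since $\p$ is prime, $\p=I+d\p$. We get a contradiction if we can find $d\notin\p$ such that $d\p$ lies in a finitely generated subideal of $\p$.

Take $h$, $a$, $N_0$ for $\p$ as in Lemma~\ref{jacobian}. Permute the variables so that Section~\ref{S:ci} applies. Let $g=(g_1,\dots,g_r)$ be elements of $\p$ that generate $\hat\p$. Call a point $P\in Z_c$ \textbf{good} if $g(P)=0$. By Theorem~\ref{valuative}, all of $\p$ vanishes at good points.

The same theorem and Lemma~\ref{jacobian} give $a(P)^{N_0}(g(P))\subseteq(g(P))^2$ for $P\in Z_c$. As $\cO_P$ is a valuation domain, we conclude that
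\begin{equation}\label{dichotomy}
a(P)^{N_0}\in(g(P))\cO_P\qquad\text{if $P\in Z_c$ is not good.}
\end{equation}

\begin{lemma}\label{idempotent}
There are $b\in\cD$ and $N$ such that $b(P)=a(P)^N$ at good points and $b(P)=0$ at the other points of $Z_c$.
\end{lemma}
\begin{proof}
Put $\gamma_j=\exp(-1/\rho_j)$. This sequence is smaller than every power of $\rho_j$, but it is not negligible along any ultrafilter. Consider a point of $Z_c$. If it is good, then $|G(z_j)|<\gamma_j|A(z_j)|^{N_0}$ for almost all $j$. If it is not, then \eqref{dichotomy} gives the opposite strict inequality.

Let $Y_j$ be the set where $H=0$ and $|G|=\gamma_j|A|^{N_0}$. We have just seen that $a$ vanishes at every point with $z_j\in Y_j$. By Lemma~\ref{uniform}, we can shrink $D$ so that it misses $Y_j$. The indicator function of $\{|G|<\gamma_j|A|^{N_0}\}$ is then locally constant on $V^c$, hence holomorphic. Lemma~\ref{extension}(2) gives $u\in\cA$ that equals $a^{2n+4}$ at good points and $0$ at the other points of $Z_c$.

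The value of $\tau u$ at a point is the value of $u$ at the point obtained by shifting indices by one. This shift does not change the values of elements of $\cD$. So $\tau u$ has the same property as $u$, and $\tau u-u$ vanishes on $Z_c$. Now apply Corollary~\ref{descent}(2).
\end{proof}

\begin{lemma}\label{good}
There is a good point.
\end{lemma}
\begin{proof}
Krull's intersection theorem in the noetherian ring $\cD/\p$, together with \eqref{closure}, shows that no power of $\hat a$ lies in $\hat\p$. So there is a formal curve $\phi\in(t\C[[t]])^n$ on which $\hat\p$ vanishes and $\hat a$ does not. (Normalize a one-dimensional domain quotient of $\C[[x]]/\hat\p$ in which $\hat a\ne0$.)

By Borel's theorem, choose $z_j$ with asymptotic expansion $\phi(\rho_j^2)$. Then $H(z_j)$ and $G(z_j)$ are $O(\rho_j^L)$ for all $L$, while $|A(z_j)|\asymp\rho_j^k$ for some $k$. Using $\Theta$, we can move $z_j$ onto $V^c$ by an amount that is $O(\rho_j^L)$ for all $L$. These estimates persist. For any ultrafilter we obtain $P\in Z_c$ with $a(P)^{N_0}\notin(g(P))\cO_P$. By \eqref{dichotomy}, $P$ is good.
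\end{proof}

Let $b$ be as in Lemma~\ref{idempotent}. It does not vanish at a good point, so $b\notin\p$. For every $u\in\p$, the product $bu$ vanishes on all of $Z_c$. By Corollary~\ref{descent}(1), $a^Nbu\in(h)$, with $N$ independent of $u$. So $d=a^Nb$ satisfies $d\notin\p$ and $d\p\subseteq(h)\subseteq\p$. This contradiction proves Theorem~A. \qed

\begin{proof}[Proof of Theorem~B]
The noetherian local ring $\cD$ has completion $\C[[x]]$. So this extension is faithfully flat, and $\cD$ is regular of dimension $n$. It has residue field $\C$ and carries the derivations $\partial/\partial x_i$, so it is excellent by \cite[Theorem~102]{M80}. It is henselian by the implicit function theorem. Excellent henselian local rings have the approximation property by Popescu's theorem \cite{Popescu}.
\end{proof}

The ring $\cD$ is free of rank $2$ over its subring of real-valued germs. That subring is therefore noetherian too, and the last proof applies to it with $\R$ in place of $\C$.

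\section{A Non-Noetherian Quasianalytic Ring}\label{S:counter}

We prove Theorem~C. Put $f=x^2+y^6$, and for a weight $M$ let
$$\|u\|_M=\sup_\alpha\ \sup_{[-1,1]^2}\frac{|\partial^\alpha u|}{|\alpha|!\,M_{|\alpha|}} .$$

\begin{lemma}\label{hump}
There are a quasianalytic weight $M$, real entire functions $v_j$, integers $k_j\ge1$ and positive numbers $y_j\to0$ $(j\ge1)$ such that
\begin{enumerate}
\item $\|fv_j\|_M\le1$;
\item $|\partial_x^{2k_j}v_j(0,y_j)|>2^{j+1}j^{2k_j}(2k_j)!\,M_{2k_j}$;
\item $|\partial_x^{2k_i}v_j(0,y_i)|\le1$ for $i<j$.
\end{enumerate}
\end{lemma}
\begin{proof}
We define the quotients $m_l$ in stages, starting from $m_1=1$. We keep $m_l$ non-decreasing and $m_l/l$ non-increasing. At stage $j$, suppose $m_1,\dots,m_N$ are given, and put $\lambda=m_N/N$. Let $M'$ be the weight obtained by continuing with $m_l'=\lambda l$ for $l>N$. Then $\lambda^ll!\le M'_l\le l!$ for all $l$.

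Fix a real smooth function $\psi$, supported in $[\frac12,2]$, with $\psi(1)=1$ and $|\psi^{(l)}|\le C^{l+1}l!^{3/2}$. Since $t^l/l!^{1/2}\le e^{t^2/2}$, there is $C'$ such that $\|\psi(\sqrt k\,y)\|_{M'}\le\frac12e^{C'k}$ for all $k\ge1$. Put
$$v=e^{-C'k}\,\psi(\sqrt k\,y)/f .$$
Then $\|fv\|_{M'}\le\frac12$. Expanding $1/f$ in powers of $x$ gives
$$|\partial_x^{2k}v(0,k^{-1/2})|=(2k)!\,e^{-C'k}k^{3k+3}.$$
As $M'_{2k}\le(2k)^{2k}$, this exceeds $2^{j+1}j^{2k}(2k)!\,M'_{2k}$ for large $k$. Fix such a $k=k_j$ and put $y_j=k_j^{-1/2}$. We take $k_j$ so large that $2y_j<1$ and $2y_j<y_i$ for all $i<j$. In particular $v$ vanishes near each $(0,y_i)$ with $i<j$.

The support of $v$ stays away from the line $y=0$, so $|\partial^\alpha v|\le C_1^{|\alpha|+1}|\alpha|!^{3/2}$ on $\R^2$ for some $C_1$. The convolutions of $v$ with Gaussians are entire and obey the same bounds. As the variance tends to $0$, each of their derivatives converges uniformly to that of $v$. Since $M'_l\ge\lambda^ll!$, their products with $f$ converge to $fv$ in the norm $\|\cdot\|_{M'}$. Let $v_j$ be such a convolution satisfying (1)--(3) with $M'$ in place of $M$.

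Because $fv_j$ is entire, $|\partial^\alpha(fv_j)|\le C_2|\alpha|!$ on $[-1,1]^2$ for some $C_2$. Choose $N'>\max(N,2k_j)$ with $M'_{N'}\ge C_2$, and put $m_l=m_l'$ for $l\le N'$. Now (1)--(3) hold however the weight is continued. Keep $m_l$ constant from $N'$ on, until $\sum1/(lm_l)$ has increased by $1$. This ends stage $j$. The resulting weight is quasianalytic.
\end{proof}

Choose signs $\sigma_j=\pm1$ successively, so that
$$\Bigl|\sum_{i\le j}\sigma_i2^{-i}\partial_x^{2k_j}v_i(0,y_j)\Bigr|\ge2^{-j}\bigl|\partial_x^{2k_j}v_j(0,y_j)\bigr| .$$
By (1), the series $g=\sum_j\sigma_j2^{-j}fv_j$ converges in $\|\cdot\|_M$ to a real element of $\cC_2(M)$. The jets of multiples of $f$ of a given order form a finite-dimensional, hence closed, subspace. So $g\in(f)+\m^k$ for all $k$, and $f$ divides $\hat g$ by \eqref{closure}.

Away from the origin we have $g/f=\sum_j\sigma_j2^{-j}v_j$, and this series may be differentiated term by term. By (2) and (3),
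$$\bigl|\partial_x^{2k_j}(g/f)(0,y_j)\bigr|\ge j^{2k_j}(2k_j)!\,M_{2k_j}.$$
Since $y_j\to0$, no germ in $\cC_2(M)$ agrees with $g/f$ away from the origin. Thus $g\notin(f)$, and Krull's intersection theorem fails in $\cC_2(M)/(f)$. So $\cC_2(M)$ is not noetherian. For $n>2$, restriction to a plane maps $\cC_n(M)$ onto $\cC_2(M)$. This proves Theorem~C. \qed

\begin{question}
The weight just constructed satisfies $m_{2k}\le2m_k$, but its series $\sum1/(km_k)$ makes almost no progress over long stretches. Can noetherianity of $\cC_n(M)$ be characterized by the way this series diverges? Our proof of Lemma~\ref{propagation} does not cover the quasianalytic weight $(\log k\cdot\log\log k)^k$.
\end{question}

\end{document}
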